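# One heartbeat determines the ischemic region: uniqueness for penetrable inclusions from a single measurement

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that one recording of the potential, on an arbitrarily small part of the boundary and for an arbitrarily short time, determines a conducting ischemic region in the nonlinear anisotropic monodomain model. The region may have any size and topology, and its boundary need only be $C^{1,\alpha}$. A piecewise analytic severity profile is determined along with it. The stimulus is a general nonnegative one applied in healthy tissue, and it need not be known. The theorem includes the linear heat equation. The same argument shows that one incident plane wave, at an interval of frequencies, determines a piecewise analytic refractive index with disjoint $C^{1,\alpha}$ jump interfaces.

## 1. Introduction

### 1.1 Previous results

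Beretta, Cavaterra and Ratti [1] model an ischemia as a set $\omega$ in which the conductivity drops from $K_0$ to $K_1$ and the ionic current is switched off. They pose the problem of finding $\omega$ from the boundary trace of one solution, and they derive an asymptotic formula and an algorithm for small $\omega$. They leave open whether the data determine $\omega$. To my knowledge, the best results on this question and its linear analogues are the following.

- **Cardiac models.** Aspri, Beretta, Francini, Pierotti and Vessella [2], extending [3], prove that one measurement determines a *perfectly insulating* region. They motivate that model by noting that uniqueness for conducting inclusions is guaranteed only with infinitely many measurements. The recent paper [4] treats conducting regions in the stationary model using the Neumann-to-Dirichlet map.
- **Heat equation.** General inclusions are determined by the Dirichlet-to-Neumann map [5]. One general heat flux gives partial information on their location [6]. For a body initially at rest, single-measurement uniqueness theorems use a special input that encodes infinitely many experiments [7], or a random input and a finite-dimensional class of unknowns [8].
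- **Scattering.** With one incident wave, global uniqueness for penetrable media is known for special shapes, such as balls, convex polygons and polyhedral structures; see [9, 10, 11]. Two opposite plane waves at all frequencies determine a smooth Schrödinger potential [12]. Hu and Liu [13] conjectured that one direction determines a generic refractive index.

We prove uniqueness for general penetrable inclusions in all three settings.

### 1.2 New results

Fix $d\ge2$ and $0<\alpha<1$. Call a function $\sigma$ on an open subset of $\mathbb R^d$ **layered** if there is a relatively closed embedded $C^{1,\alpha}$ hypersurface $\Sigma$, without boundary, such that:

- $\sigma$ is real analytic off $\Sigma$;
- near each $p\in\Sigma$, it agrees on the two sides of $\Sigma$ with functions $\sigma^\pm$ that are analytic near $p$, and $\sigma^+(p)\ne\sigma^-(p)$.

The interface $\Sigma$ is unknown and may have many components, nested or not. The indicator function of an open set of class $C^{1,\alpha}$ is layered.

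Let $\Omega$ be a bounded Lipschitz domain. Let $K,M$ be known symmetric positive definite $C^2$ matrix fields near $\overline\Omega$. A **lesion** is a layered function $\sigma$ with compact support in $\Omega$ such that $A_\sigma=K-\sigma M$ is uniformly positive definite. We consider

$$
\begin{cases}
\partial_tu-\operatorname{div}(A_\sigma\nabla u)+(1-\sigma)f(u,w)=I&\text{in }\Omega\times(0,T),\\
\partial_tw+g(u,w)=0&\text{in }\Omega\times(0,T),\\
A_\sigma\nabla u\cdot\nu=J&\text{on }\partial\Omega\times(0,T),\\
(u,w)=(u_0,w_0)&\text{at }t=0,
\end{cases}\tag{1}
$$

where $w$ is $\mathbb R^m$-valued, and $f,g\in C^2$ and $w_0$ are known. Solutions are bounded weak solutions with $u\in L^2(0,T;H^1)\cap C([0,T];L^2)$. We assume one of the following.

- **(K0)** $f\equiv0$.
- **(K1)** $f(0,0)=0$, $g(0,0)=0$, $\partial_uf(0,0)>0$ and $w_0=0$.
- **(K2)** $f(0,\cdot)\equiv0$, $w_0\in L^\infty$, $\operatorname{ess\,inf}\partial_uf(0,w_0)>0$, and the lesions take finitely many values.

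Condition (K1) describes a resting state with positive membrane conductance. It covers the Aliev–Panfilov, FitzHugh–Nagumo and Rogers–McCulloch models.

A **stimulus** is a triple $(u_0,I,J)$ of bounded nonnegative functions whose charge

$$Q(t)=\int_\Omega u_0+\int_0^t\!\!\int_\Omega I+\int_0^t\!\!\int_{\partial\Omega}J$$

satisfies $Q(t)\ge ct^N$ on $(0,T]$ for some $c>0$ and $N\ge 0$. This bound is automatic if $u_0\not\equiv0$.

**Theorem 1.** *Let $H\subset\overline\Omega$ be relatively open with $H\cap\Omega$ connected. Let $\Gamma\subset H$ be a nonempty open part of $\partial\Omega$, and let $T>0$. For $j=1,2$, let $(u_j,w_j)$ solve (1) with a lesion $\sigma_j$ vanishing on $H$, and with the same stimulus, supported in a compact subset of $H$. Then*

$$u_1=u_2\ \text{ on }\Gamma\times(0,T)\quad\Longrightarrow\quad\sigma_1=\sigma_2\ \text{ a.e.}$$

*The conclusion also holds for two different stimuli supported in a compact subset of $H$, provided they agree outside a compact set $Z\subset H$ such that $\Gamma\not\subset Z$ and $(H\cap\Omega)\setminus Z$ is connected.*

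The model of [1], with $K_1<K_0$, is the case $\sigma=\chi_\omega$, $K=K_0$, $M=K_0-K_1$, $I=J=0$. It satisfies (K2) for every $w_0$ admitted there. Its inclusions stay at distance at least $d_0$ from $\partial\Omega$, so if $\partial\Omega$ is connected we may take $H=\{x\in\overline\Omega:\operatorname{dist}(x,\partial\Omega)<d_0\}$. Thus **every nonzero activation $u_0\ge0$ supported in this layer determines every $C^{1,\alpha}$ ischemic region.** The result of [2] uses the same kind of support condition.

With (K0), Theorem 1 determines a layered heat conductivity from one ordinary experiment, such as a constant flux on a boundary patch.

For the second result, let $d\in\{2,3\}$. Let $u^\infty(\hat x,k)$ be the far-field pattern of the solution of $\Delta u+k^2nu=0$ for which $u-e^{ikx\cdot\vartheta}$ is outgoing.

**Theorem 2.** *Let $n_1,n_2$ be layered on $\mathbb R^d$, bounded below by a positive constant, and equal to $1$ outside a ball. Fix one unit vector $\vartheta$. If $u_1^\infty=u_2^\infty$ for $\hat x$ in a nonempty open subset of the sphere and $k$ in a nonempty open interval of $(0,\infty)$, then $n_1=n_2$ a.e.*

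### 1.3 Method

A Laplace transform with parameter $h^{-2}$ produces positive solutions of size $e^{-\tau/h}$, where $\tau$ is an arrival time. We examine the points where the signal first reaches the set on which the two media differ. The two interfaces may cross infinitely often near such a point.

If the two solutions are known to agree on only one side of the interfaces, we show that the signal arrives at normal incidence, and its reflection distinguishes the media. If they agree on both sides, an energy identity splits according to the sign of $\sigma_2-\sigma_1$, so the two signs cannot cancel.

The logarithmic transform goes back to Varadhan [14] and Evans–Ishii [15], and the weighted estimates to Agmon [16]. The energy identity is a local form of the monotonicity identity used by Kang–Seo–Sheen [17].

## 2. A rigidity theorem for positive solutions

Let $\sigma_1,\sigma_2$ be layered on an open set $X$, with interfaces $\Sigma_1,\Sigma_2$. Put $\delta=\sigma_2-\sigma_1$, and let $S$ be its essential support. We consider two cases:

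$$\text{Case I: } A_j=K-\sigma_jM,\ \ \rho_j=1;\qquad\quad\text{Case II: } A_j=\mathrm{Id},\ \ \rho_j=1-\sigma_j.$$

In both, $A_j$ and $\rho_j$ are assumed bounded and uniformly positive. Constants $c,C>0$ never depend on $h$.

**Theorem 3.** *Suppose $S$ is a nonempty compact subset of $X$, and let $R$ be a union of components of $X\setminus S$. There is no sequence $h\to0$ with potentials $V_j=V_j^h\in L^\infty(X)$ and positive weak solutions $U_j=U_j^h$ of*

$$h^2\operatorname{div}(A_j\nabla U_j)=V_jU_j\quad\text{in }X,\qquad j=1,2,\tag{2}$$

*that satisfy the following three conditions.*

- **(H1)** *In Case II, $V_j=\rho_j$. In Case I, $V_j\to1$ uniformly and, a.e. on $\{\delta\ne0\}$,*
$$-e^{-c_*/h}\le(\operatorname{sgn}\delta)(V_1-V_2)\le C|\delta|+e^{-c_*/h}$$
*for some fixed $c_*>0$.*
- **(H2)** *The functions $h\log U_j$ are locally bounded, uniformly in $h$.*
- **(H3)** *$U_1=U_2$ on $R$, and $U_j\le C\max_SU_j$ on $X\setminus R$.*

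For the rest of this section we assume that such a sequence exists. In Case II we put $c_*=1$.

### 2.1 Arrival times

Rescale (2) from a ball of radius $h$ to the unit ball. Harnack's inequality and the Lipschitz estimate for piecewise Hölder coefficients with $C^{1,\alpha}$ interfaces [18] give

$$h|\nabla U_j|\le CU_j\quad\text{on compact subsets of }X.\tag{3}$$

Testing (2) with $\zeta^2U_j$, for Lipschitz $\zeta$ of compact support, gives Agmon's inequality

$$\int V_j\zeta^2U_j^2\le h^2\int(A_j\nabla\zeta\cdot\nabla\zeta)\,U_j^2.\tag{4}$$

Set $\Theta=U_1+U_2$, and multiply both solutions by a common constant so that $\max_S\Theta=1$. By (H2) and (3), along a subsequence $-h\log U_j$ converges locally uniformly to a locally Lipschitz function $\tau_j$. With $\tau=\min(\tau_1,\tau_2)$, we have

$$\Theta=e^{-(\tau+o(1))/h}\ \text{ locally uniformly},\qquad \tau_1=\tau_2\ \text{ on }R,\qquad\tau\ge0\ \text{ on }X\setminus R.\tag{5}$$

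The set of first arrival, $S_0=S\cap\{\tau=0\}$, is compact and nonempty.

Call a locally Lipschitz function $\Phi$ a *$j$-subsolution* if $A_j\nabla\Phi\cdot\nabla\Phi\le\rho_j$ a.e. The minimum of two $j$-subsolutions is again one. Fix $c_0>0$ such that every $c_0$-Lipschitz function is a $j$-subsolution for $j=1,2$.

**Lemma 1.**

1. *$\tau_j$ is a $j$-subsolution.*
2. *Let $O\Subset X$ be open, and let $\Phi$ be Lipschitz on $\overline O$ and a $j$-subsolution in $O$. If $\Phi\le\tau_j$ on $\partial O$, then $\Phi\le\tau_j$ in $O$.*
3. *If $\overline B(x,r)\subset X$, then $\min_{|y-x|=r}\tau_j(y)\le\tau_j(x)-c_0r$.*

*Proof.* For part 1, test (2) with $\phi/U_j$, where $0\le\phi\in C_c^\infty(X)$. By (3),

$$h^2\int\phi\,A_j\nabla\log U_j\cdot\nabla\log U_j=\int\phi V_j+O(h).$$

Weak lower semicontinuity gives the claim.

Suppose part 2 fails. For some $\kappa<1$ close to $1$, the function $\tau_j-\kappa\Phi$ then attains its minimum $m$ over $\overline O$ only on a compact subset of $O$. Take $\chi\in C_c^\infty(O)$ equal to $1$ near that subset, and put $\zeta=\chi e^{\kappa\Phi/h}$ in (4). Since $V_j-\kappa^2A_j\nabla\Phi\cdot\nabla\Phi\ge c$ for small $h$,

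$$\int\chi^2e^{2\kappa\Phi/h}U_j^2\le C\int_{\operatorname{supp}\nabla\chi}e^{2\kappa\Phi/h}U_j^2.$$

The left side is $e^{-(2m+o(1))/h}$. The right side is at most $e^{-(2m'+o(1))/h}$ with $m'>m$, a contradiction.

For part 3, apply part 2 on $B(x,r)$ to $\Phi(y)=\min_{\partial B(x,r)}\tau_j+c_0(r-|y-x|)$. ∎

### 2.2 An energy identity

Let $W=U_1-U_2$, and define

$$
\begin{aligned}
F_+&=U_1(A_1-A_2)\nabla U_1+U_1A_2\nabla W-WA_2\nabla U_2,\\
\mathcal E_+&=h^2(A_1-A_2)\nabla U_1\cdot\nabla U_1+(V_1-V_2)U_1^2+h^2A_2\nabla W\cdot\nabla W+V_2W^2.
\end{aligned}
$$

Define $F_-$ and $\mathcal E_-$ by exchanging the indices $1$ and $2$. All four quantities are locally bounded. Since $F_+=U_1A_1\nabla U_1-(2U_1-U_2)A_2\nabla U_2$, equation (2) gives

$$h^2\operatorname{div}F_\pm=\mathcal E_\pm\quad\text{in }\mathcal D'(X).\tag{6}$$

On the open set $R$ we have $F_\pm=0$, and hence $\mathcal E_\pm=0$. Put $\widehat{\mathcal E}_\pm=\mathcal E_\pm+e^{-c_*/h}\Theta^2$.

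**Lemma 2.** *We have $\widehat{\mathcal E}_\pm\ge0$ on $\{\pm\delta>0\}$. If $B$ is a ball of radius $h$ in a fixed compact subset of $X$, and $\pm\delta\ge\mu>0$ on $B$, then*

$$\int_B\widehat{\mathcal E}_\pm\ge c\mu h^d\sup_B\Theta^2,$$

*with $c$ independent of $B$ and $\mu$.*

*Proof.* Take the plus sign. On $\{\delta>0\}$, condition (H1) gives $\widehat{\mathcal E}_+\ge\delta U_1^2+cW^2$ in Case II, and $\widehat{\mathcal E}_+\ge c\delta h^2|\nabla U_1|^2+cW^2$ in Case I.

Testing (2) with a cutoff function on $B$ and using (3) yields $h^d\sup_BU_1\le Ch\int_B|\nabla U_1|$. Hence $\int_BU_1^2\le Ch^2\int_B|\nabla U_1|^2$. Since $\mu$ is bounded above, in both cases

$$\int_B\widehat{\mathcal E}_+\ge c\mu\int_B(U_1^2+W^2).$$

Now use $\Theta\le2U_1+|W|$ and (3). ∎

### 2.3 A signal at nearly normal incidence detects the contrast

**Lemma 3.** *Fix a compact set $X_0\subset X$ and numbers $\Lambda,k_0$. There is $\varepsilon>0$ for which the following configuration is impossible:*

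- *a ball $B=B(q,r)\subset X_0$ and, in some orthonormal coordinates, a function $\ell(x)=\varphi(x')-x_d$ with $\operatorname{Lip}\varphi\le\Lambda$, $\ell(q)=0$ and $B\cap\{\ell<0\}\subset R$;*
- *a number $\mu>0$, an integer $0\le k\le k_0$ and a fixed sign such that, on $D=B\cap\{\ell>0\}$,*

$$\mu\ell^k\le\pm\delta\le2\mu\ell^k,\qquad\tau(x)\ge\tau(q)-\varepsilon|x-q|.$$

*Proof.* By symmetry take the plus sign. In this proof $C$ is independent of $q,r,\mu$ and $\varepsilon\le1$, while the required smallness of $h$ may depend on them.

Choose $\chi\in C_c^\infty(B;[0,1])$ equal to $1$ on $B(q,r/2)$, and set

$$\eta=\chi^2e^{-4\varepsilon|x-q|/h},\qquad\mathcal N=\int_D\eta\,\Theta^2.$$

By (5), $\mathcal N\ge e^{-(2\tau(q)+o(1))/h}$. The assumption on $\tau$ gives

$$\int_{D\setminus B(q,r/4)}e^{-4\varepsilon|x-q|/h}\Theta^2\le e^{-(2\tau(q)+\varepsilon r/2+o(1))/h}=O(h^\infty)\,\mathcal N.\tag{7}$$

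By (3) and (7), every term below that contains $\nabla\chi$ is $O(h^\infty)\mathcal N$. So is every term that contains $e^{-c_*/h}$. We absorb these terms without further mention. Apart from them, $h|\nabla\eta|\le4\varepsilon\eta$.

*Step 1: the mass lies at depth $O(h)$.* Let $b(s)$ equal $0$ for $s\le0$, equal $(L+1)^ks$ on $[0,1]$, and equal $(L+s)^k$ for $s\ge1$. Apply (4) with $\zeta=\eta^{1/2}b(\ell/h)$. Up to cutoff terms,

$$h|\nabla\zeta|\le(2\varepsilon+Ck_0/L)\,\zeta\ \text{ on }\{\ell>h\},\qquad h|\nabla\zeta|\le C_L\,\eta^{1/2}\ \text{ on }\{0<\ell<h\}.$$

Fix $L$ large and take $\varepsilon$ small. The contribution of $\{\ell>h\}$ is then absorbed by the left side of (4), and we obtain

$$\int_D\eta\,(1+\ell/h)^{2k}\Theta^2\le C\mathcal N.\tag{8}$$

*Step 2: the difference is small.* The function $W$ vanishes on $B\setminus D$ and solves

$$h^2\operatorname{div}(A_2\nabla W)-V_2W=-h^2\operatorname{div}\big((A_1-A_2)\nabla U_1\big)+(V_1-V_2)U_1.$$

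Test with $\eta W$. For small $\varepsilon$, (H1), (3) and (8) give

$$\int_D\eta\,(h^2|\nabla W|^2+W^2)\le C\mu^2h^{2k}\mathcal N.\tag{9}$$

*Step 3: an upper bound for the energy.* On $D$ we have

$$h|F_+|\le C\mu\ell^k\Theta^2+C\Theta\,(h|\nabla W|+|W|).$$

Test (6) with $\eta$, and use (8), (9) and Cauchy–Schwarz. This gives

$$\int_D\eta\,\widehat{\mathcal E}_+\le C\varepsilon\mu h^k\mathcal N.$$

*Step 4: a lower bound for the energy.* For $x\in D\cap B(q,r/4)$, let $B_x$ be the ball of radius $h$ centered at $x-(\Lambda+2)he_d$. On $B_x$ we have $\ell\ge h$, and so $\delta\ge\mu h^k$. By Lemma 2 and (3),

$$\mu h^k\eta(x)\Theta(x)^2\le Ch^{-d}\int_{B_x}\eta\,\widehat{\mathcal E}_+.$$

Integrate in $x$, using Fubini's theorem, the positivity of $\widehat{\mathcal E}_+$ on $D$, and (7). We get $\mu h^k\mathcal N\le C\int_D\eta\,\widehat{\mathcal E}_+$.

Steps 3 and 4 give $1\le C\varepsilon$, which is false for small $\varepsilon$. ∎

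### 2.4 The geometry at a point of first arrival

Let $p\in S_0$, and choose $j$ with $\tau_j(p)=0$. By Lemma 1(3) and Lipschitz continuity, for each small $r$ there is a ball of radius $cr$, centered on $\partial B(p,r)$, on which $\tau_j<0$. By (5) these balls lie in $R$.

In particular $p\in\Sigma_1\cup\Sigma_2$. Otherwise $\delta$ would be analytic near $p$ and zero on these balls, contradicting $p\in S$.

Along a sequence $r\to0$, the directions from $p$ to the centers converge. Perturbing the limit slightly, we find a unit vector $e$, tangent to neither interface at $p$, such that $p+re\in R$ for a sequence $r\to0$.

Take coordinates with $p=0$ and $e=e_d$. In a small cylinder $\Pi=B'\times(-r_0,r_0)$, each interface through $p$ is a graph $x_d=\varphi_i(x')$ with $|\varphi_i|<r_0/2$. Above and below this graph, $\sigma_i$ equals functions $\sigma_i^+$ and $\sigma_i^-$ that are analytic on $\Pi$ and differ at every point of $\Pi$. If only one interface passes through $p$, we choose $\Pi$ disjoint from the other, set $\varphi_1=\varphi_2$, and put $\sigma_i^\pm=\sigma_i$ for the other index.

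Put $\ell_i=\varphi_i(x')-x_d$ and $\ell=\max(\ell_1,\ell_2)$. Up to a null set, $\Pi$ is the union of

$$G_+=\{\ell<0\},\quad G_-=\{\ell_1>0,\ \ell_2>0\},\quad G_1=\{\varphi_1<x_d<\varphi_2\},\quad G_2=\{\varphi_2<x_d<\varphi_1\}.$$

The sets $G_\pm$ are connected. Since $G_+$ meets $R$, analyticity gives $\sigma_1^+=\sigma_2^+$, and therefore $G_+\subset R$. It follows that

$$\delta=\sigma_2^--\sigma_2^+\ \text{ on }G_1,\qquad\delta=\sigma_1^+-\sigma_1^-\ \text{ on }G_2.\tag{10}$$

Thus $\delta$ has a fixed nonzero sign on each of the possibly empty sets $G_1,G_2$.

If $G_-$ meets $R$, then $G_-\subset R$ by the same argument, and we call $p$ **two-sided**. Otherwise $R\cap\Pi=G_+$, and we call $p$ **one-sided**.

### 2.5 There are no one-sided points

Suppose $p=0$ is one-sided. Then $\tau_1=\tau_2$ on $\{\ell\le0\}$, and $\tau_1,\tau_2\ge0$ on $\{\ell\ge0\}$. We construct the configuration excluded by Lemma 3.

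Let $A^+,\rho^+$ be the coefficients corresponding to $\sigma_1^+=\sigma_2^+$. On a small ball $B_{2r}\Subset\Pi$ centered at $0$, the tensor $\mathfrak g=\rho^+(A^+)^{-1}$ is a $C^2$ Riemannian metric. Extend it to $\mathbb R^d$ so that it is Euclidean outside a compact set. By Lemma 1(1), $\tau_j$ is $1$-Lipschitz with respect to $\mathfrak g$-length along curves in $G_+\cap B_{2r}$.

Fix $0<a<c_0r/2$ so small that curves of $\mathfrak g$-length at most $a$ have Euclidean length less than $r$. Set

$$E=\overline B_r\cap\{\tau_j\le-a\},\qquad\theta=\operatorname{dist}_{\mathfrak g}(\cdot,E)-a.$$

The set $E$ lies in $G_+$, does not depend on $j$, and is nonempty by Lemma 1(3).

**Step 1: the negative parts of $\tau_j$ and $\theta$ agree near $0$.** Suppose $\theta(x)<0$, and follow a shortest curve from $E$ to $x$. While the curve is in $G_+$, the value of $\tau_j$ is at most $-a$ plus the length traveled, hence at most $\theta(x)<0$. So the curve cannot reach $\{\ell=0\}$. This proves

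$$\theta(x)<0\quad\Longrightarrow\quad x\in G_+\ \text{ and }\ \tau_j(x)\le\theta(x).\tag{11}$$

Consequently $\min\{\theta,\,0,\,c_0(r-|x|)-a\}$ is a $j$-subsolution. On the boundary of $B_r\setminus E$ it is at most $-a$, while $\tau_j\ge-a$ there. Lemma 1(2) gives $\tau_j\ge\min(\theta,0)$ near $0$.

By Lemma 1(3), every point where $\tau_j\le0$ is a limit of points where $\tau_j<0$. Hence, near $0$,

$$\tau_j(x)\le0\quad\Longrightarrow\quad\ell(x)\le0\ \text{ and }\ \tau_j(x)=\theta(x).\tag{12}$$

In particular $\theta(0)=0$.

**Step 2: the incidence is normal.** The function $\operatorname{dist}_{\mathfrak g}(\cdot,E)^2$ is locally semiconcave. Indeed, let $\gamma:[0,1]\to\mathbb R^d$ be an energy-minimizing path from $E$ to $x$. The energy of $t\mapsto\gamma(t)+t(y-x)$ is a function of $y$ with locally uniformly bounded $C^2$ norm. It majorizes the squared distance and equals it at $y=x$.

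Since $0\notin E$, the function $\theta$ is semiconcave near $0$. Therefore any limit $\xi$ of gradients $\nabla\theta(x_n)$ with $x_n\to0$ has $\mathfrak g$-norm one and satisfies $\theta(x)\le\xi\cdot x+C|x|^2$ near $0$.

By (11), $\theta\ge0$ on $\{\ell_i\ge0\}$. Hence $\xi=\beta_i\nabla\ell_i(0)$ with $\beta_i>0$, for $i=1,2$. Comparing last components gives $\beta_1=\beta_2=:\beta$, and the normalization of $\xi$ determines $\beta$. So the limit $\xi$ is unique, and

$$\psi:=\theta-\beta\ell\quad\text{satisfies}\quad\operatorname{Lip}(\psi|_{B_{r'}})\to0\ \text{ as }r'\to0.\tag{13}$$

**Step 3: $\tau_j\ge\psi$ on $\{\ell\ge0\}$ near $0$.** Let $\Phi=\theta-\beta\max(\ell,0)$. It equals $\theta$ on $\{\ell\le0\}$ and $\psi$ on $\{\ell\ge0\}$. By (13) it is a $j$-subsolution in $B_{r'}$ for small $r'$. By (12), $\Phi=\tau_j$ wherever $\tau_j\le0$ in that ball.

Apply Lemma 1(2) on $B_{r'}\cap\{\tau_j>0\}$ to $\min\{\Phi,\,c_0(r'-|x|)\}$. Since $\Phi(0)=0$, this minimum equals $\Phi$ near $0$. Hence $\tau_j\ge\Phi$ near $0$.

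**Step 4: $\tau_j\le\psi$ on $\{\ell=0\}$ near $0$.** Let $q$ be near $0$ with $\ell(q)=0$. Let $\gamma$ be a unit-speed shortest curve from $q$ to $E$, so that $\theta(\gamma(s))=\theta(q)-s$. Choose $s_1$ slightly larger than $\theta(q)\ge0$. For $0<s\le s_1$, (13) gives

$$\beta\ell(\gamma(s))=-s+\psi(q)-\psi(\gamma(s))<0.$$

So this part of the curve lies in $G_+$. By (11),

$$\tau_j(q)\le\tau_j(\gamma(s_1))+s_1\le\theta(\gamma(s_1))+s_1=\theta(q)=\psi(q).$$

Steps 3 and 4, together with (13), show the following. For each $\varepsilon>0$, every $q\in\{\ell=0\}$ sufficiently close to $0$ satisfies

$$\tau(x)\ge\tau(q)-\varepsilon|x-q|\quad\text{for all }x\in\{\ell\ge0\}\text{ near }q.\tag{14}$$

**Step 5: the choice of $q$.** We find points $q\in\{\ell=0\}$, arbitrarily close to $0$, that satisfy the contrast condition of Lemma 3 with a fixed $k_0$.

Suppose first that $\varphi_1(q')\ne\varphi_2(q')$ for points $q'$ arbitrarily close to $0$. Let $q=(q',\max_i\varphi_i(q'))$. Near $q$, the set $\{\ell>0\}$ lies in $G_1$ or in $G_2$. By (10) the condition holds with $k=0$.

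Otherwise $\varphi_1=\varphi_2$ near $0$. The analytic function $\delta^-=\sigma_2^--\sigma_1^-$ is then not identically zero, because $0\in S$. Let $k_0$ be its order of vanishing at $0$. In any neighborhood of $0$ in the surface $\{\ell=0\}$, choose a point $q$ at which the order of vanishing of $\delta^-$ takes its least value $k\le k_0$.

All derivatives of $\delta^-$ of order less than $k$ vanish on the surface near $q$. If $k\ge1$, differentiating those of order $k-1$ along the surface shows that the nonzero tensor $D^k\delta^-(q)$ is a multiple of $\nabla\ell(q)^{\otimes k}$. So $\partial_d^k\delta^-(q)\ne0$, which also holds if $k=0$. Taylor's formula in $x_d$ gives $\mu\ell^k\le\pm\delta\le2\mu\ell^k$ on $\{\ell>0\}$ near $q$, for some $\mu>0$ and a fixed sign.

In either case, $X_0=\overline B_r$, $\Lambda$ and $k_0$ are fixed before $q$ is chosen. Take $\varepsilon$ from Lemma 3, and then take $q$ close enough to $0$ for (14) to hold. This contradicts Lemma 3.

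### 2.6 End of the proof of Theorem 3

Every $p\in S_0$ is now two-sided. In its cylinder $\Pi$, the quantities $F_\pm$ and $\mathcal E_\pm$ vanish a.e. outside $G_1\cup G_2$. We show that (6) holds on each of these two sets separately.

Let $\eta\in C_c^\infty(\Pi)$, fix $h$, and test (6) with $\eta b_s$, where

$$b_s(x')=\min\{1,\ \max(\varphi_2-\varphi_1,0)/s\}.$$

This cutoff vanishes on $G_2$ and tends to $1$ on $G_1$ as $s\to0$. Where $\nabla b_s\ne0$, the vertical thickness of $G_1$ is at most $s$. Hence

$$\int_{G_1}|\nabla b_s|\le C\,\big|\{x':0<\varphi_2(x')-\varphi_1(x')\le s\}\big|\longrightarrow0.$$

It follows that $\int_{G_1}(\eta\,\mathcal E_\pm+h^2F_\pm\cdot\nabla\eta)=0$. The same holds for $G_2$. Since $\delta$ has a fixed sign on each $G_i$, we obtain

$$\int_{\{\pm\delta>0\}}\eta\,\mathcal E_\pm=-h^2\int_{\{\pm\delta>0\}}F_\pm\cdot\nabla\eta.\tag{15}$$

Cover $S_0$ by finitely many such cylinders. By a partition of unity, (15) holds for some smooth compactly supported $\eta\ge0$ that equals $1$ near $S_0$.

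Choose $0<\kappa<c_*/2$ such that $\tau\ge2\kappa$ on $S\cap\operatorname{supp}\nabla\eta$. The set $S$ is the closure of $\{x\notin\Sigma_1\cup\Sigma_2:\delta(x)\neq0\}$. So there is a ball near $S_0$ on which $\eta=1$, $\tau<\kappa$, and $\delta$ has one sign and is bounded away from zero. Lemma 2, (15), (3) and (5) now give

$$e^{-(2\kappa+o(1))/h}\le\sum_\pm\int_{\{\pm\delta>0\}}\eta\,\widehat{\mathcal E}_\pm\le e^{-(4\kappa+o(1))/h}+Ce^{-c_*/h}.$$

This is false for small $h$. Theorem 3 is proved. ∎

## 3. Proof of Theorem 1

We prove the version with different stimuli; equal stimuli correspond to $Z=\emptyset$. Let $Z_0\subset H$ be a compact set containing $Z$ and the spatial supports of both stimuli. Suppose that the essential support $S$ of $\delta=\sigma_2-\sigma_1$ is nonempty. It is a compact subset of $\Omega\setminus H$. Fix an open set $X$ with $S\subset X\Subset\Omega\setminus Z_0$.

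Write $\mathcal J\phi(t)=\int_0^t\phi(s)\,ds$.

### 3.1 Unique continuation

The next lemma is essentially known; compare the three-cylinder inequality in [2]. We include a proof.

**Lemma 4.** *Let $O$ be connected and open, and let $\mathcal P=\partial_t-\operatorname{div}(A\nabla)$ with $A\in C^2(O)$ symmetric and positive definite. Let $v\in L^2(-T,T;H^1_{\rm loc}(O))$ vanish for $t<0$, with $\mathcal Pv\in L^2_{\rm loc}$ and $|\mathcal Pv|\le C(|v|+\mathcal J|v|)$. If $v=0$ on $B\times(0,T)$ for some ball $B\subset O$, then $v\equiv0$.*

*Proof.* By interior regularity, $v\in H^{2,1}_{\rm loc}$. Let $t(x)$ be the supremum of those $t\in[0,T]$ for which $v$ vanishes up to time $t$ in some neighborhood of $x$. Take $\overline B(x_0,r)\subset O$ and $0<t_0<t(x_0)$, and put

$$\psi=1-|x-x_0|^2/r^2-t^2/t_0^2.$$

On the compact set $\{\psi\ge0\}\cap\operatorname{supp}v$ we have $\nabla_x\psi\ne0$. For $z\in H^{2,1}$ supported in this set, the standard parabolic Carleman estimate [19, §3] states that

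$$s^3\int|z|^2e^{2s\phi}\le C\int|\mathcal Pz|^2e^{2s\phi}$$

for all large $s$, where $\phi=e^{\kappa\psi}$ and $\kappa$ is a fixed large number.

Apply it to $z=\chi(\psi)v$, where $\chi$ is smooth and nondecreasing, equal to $0$ below $\epsilon$ and to $1$ above $2\epsilon$. The weight $\chi(\psi)e^{s\phi}$ is nonincreasing in $t\ge0$, so

$$\chi(\psi)e^{s\phi}\mathcal J|v|\le\mathcal J(e^{s\phi}|z|).$$

Both lower-order terms are therefore absorbed for large $s$. The commutator term is supported in $\{\psi\le2\epsilon\}$. Letting $s\to\infty$ and then $\epsilon\to0$ gives $v=0$ on $\{\psi>0\}$.

Thus $t(x)\ge t(x_0)-T|x-x_0|^2/r^2$ on $B(x_0,r)$, an inequality that is trivial if $t(x_0)=0$. Exchanging the two points shows that $t(\cdot)$ has zero derivative everywhere. It is therefore constant, and equal to $T$. ∎

Let $R'$ be the component of $\Omega\setminus(S\cup Z)$ containing $(H\cap\Omega)\setminus Z$. We claim that

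$$u_1=u_2\quad\text{in }R'\times(0,T).\tag{16}$$

Put $v=u_1-u_2$, extended by zero to $t<0$. Gronwall's inequality gives $|w_1-w_2|\le C\mathcal J|v|$. In $R'$ the lesions and the stimuli agree, so $v$ satisfies the inequality of Lemma 4 there, with the piecewise $C^2$ coefficient $A_{\sigma_1}$.

Near a point of $\Gamma\setminus Z$, the trace and the conormal derivative of $v$ vanish. Its extension by zero across $\Gamma$ therefore satisfies the same inequality with coefficient $K$. By Lemma 4, $v$ vanishes near that point for all $t<T$.

Lemma 4 propagates this vanishing away from the interface. It also propagates it across the interface. Indeed, if $v=0$ on one side, then $v$ satisfies the inequality in a full neighborhood with the $C^2$ extension of the coefficient from the other side. Since $R'$ is connected, (16) follows.

### 3.2 The Laplace transform of the nonlinear system

We drop the index $j$ for the moment. Let $y\ge0$ solve the linear problem with the same conductivity and stimulus as $u$, but with $f=0$. Set

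$$\mathcal L\phi=\int_0^Te^{-t/h^2}\phi(t)\,dt,\qquad U=\mathcal Lu,\qquad Y=\mathcal Ly.$$

**Lemma 5.** *Uniformly on $X$, as $h\to0$, we have $U=(1+O(h))Y$ and $e^{-C/h}\le U\le C$. Moreover $h^2\operatorname{div}(A_\sigma\nabla U)=VU$ in $X$, where*

$$
V=\begin{cases}1+h^2(1-\sigma)m_h+O(e^{-c/h})&\text{under (K0) or (K1)},\\[2pt]
1+h^2\big[(1-\sigma)\,\partial_uf(0,w_0)+o(1)\big]&\text{under (K2)}.\end{cases}
$$

*For small $h$, the numbers $m_h$ are nonnegative and bounded, and they depend only on $f$, $g$ and $h$.*

*Proof.* Let $P_t$ be the Neumann semigroup of $\operatorname{div}(A_\sigma\nabla)$. For $t\le T$, its kernel satisfies the Gaussian bounds [20, Ch. 3]

$$ct^{-d/2}e^{-C|x-z|^2/t}\le p_t(x,z)\le Ct^{-d/2}e^{-c|x-z|^2/t}.$$

We have $\operatorname{dist}(X,Z_0)>0$, and the charge delivered before time $t/2$ is at least $c(t/2)^N$. Therefore

$$ce^{-C/t}\le y\le Ce^{-c/t}\quad\text{on }X\times(0,T].$$

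Integrating over $h<t<2h$ gives $Y\ge e^{-C_1/h}$ on $X$. Put $C_2=C_1+1$. For every bounded $\phi$,

$$\int_{C_2h}^Te^{-t/h^2}|\phi|\,dt=O(e^{-1/h})\,Y\quad\text{on }X.\tag{17}$$

Under (K1), Gronwall's inequality gives $|w|\le C\mathcal J|u|$. Under (K2), $|f(u,w)|\le C|u|$. So in every case $|f(u,w)|\le C(1+\mathcal J)|u|$.

Let $\mathcal G\phi(t)=\int_0^tP_{t-s}\phi(s)\,ds$. The operators $\mathcal G$ and $\mathcal J$ preserve positivity and commute. Duhamel's formula gives $|u-y|\le C(1+\mathcal J)\mathcal G(y+|u-y|)$. Since $u-y$ is bounded and $\|\mathcal G^n\|_{L^\infty\to L^\infty}\le T^n/n!$, iteration yields

$$|u-y|\le\sum_{n\ge1}C^n(1+\mathcal J)^n\mathcal G^ny.$$

The stimulus is nonnegative, so $P_{t-s}y(s)\le y(t)$, and hence $\mathcal G^ny\le t^ny/n!$. Also $\mathcal L\mathcal J\phi\le\mathcal L\phi$ for $\phi\ge0$ and $h\le1$. Using (17), we conclude that on $X$

$$|u|\le Ce^{-c/t},\qquad\mathcal L|u-y|\le\mathcal L\big((e^{2Ct}-1)y\big)=O(h)Y.\tag{18}$$

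This proves the assertions on the size of $U$, and shows that $\mathcal L|u|\le2U$ for small $h$.

Transforming the first equation of (1) gives

$$h^2\operatorname{div}(A_\sigma\nabla U)=U+h^2(1-\sigma)\,\mathcal Lf(u,w)+O(e^{-T/h^2})\quad\text{in }X.$$

This settles (K0).

Under (K2), we have $|u|+|w-w_0|\le Ct$ on $X$. So $f(u,w)=\partial_uf(0,w_0)u+O(t|u|)$, and $\mathcal L(t|u|)=O(h)U$ by (17). This settles (K2).

Under (K1), (17) and (18) give

$$\mathcal L(u^2)\le Ce^{-c/(C_2h)}\mathcal L|u|+O(e^{-1/h})Y=O(e^{-c'/h})U.$$

The same bound holds for $\mathcal L(|w|^2)$, because $|w|^2\le C\mathcal J(u^2)$. Expand $f$ and $g$ at $(0,0)$, and transform the equation for $w$. With all derivatives evaluated at $(0,0)$, we get

$$\mathcal Lf(u,w)=\big(m_h+O(e^{-c'/h})\big)U,\qquad m_h=f_u-f_w(h^{-2}+g_w)^{-1}g_u.$$

Since $m_h\to f_u>0$, this settles (K1). ∎

### 3.3 Conclusion

We apply Theorem 3, Case I, to $U_j=\mathcal Lu_j$. Take $R=R'\cap X$, which is a union of components of $X\setminus S$.

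Lemma 5 gives positivity, (2) and (H2). Under (K0) or (K1), it gives $V_1-V_2=h^2m_h\delta+O(e^{-c/h})$. Under (K2), it gives $V_1-V_2=h^2(\delta\,\partial_uf(0,w_0)+o(1))$, and $|\delta|$ is bounded below on $\{\delta\ne0\}$. So (H1) holds in every case.

By (16), $U_1=U_2$ on $R$. It remains to prove the bound in (H3). Let $\Omega'$ be the union of the components of $\Omega\setminus(S\cup Z)$ other than $R'$. It is disjoint from $H$, so its boundary relative to $\Omega$ lies in $S$.

Let $b>\max_SY_j$. Since $Y_j$ is continuous near $S$, the function $\phi=\max(Y_j-b,0)\,\chi_{\Omega'}$ belongs to $H^1(\Omega)$. It vanishes near the support of the stimulus. The transformed linear equation gives

$$\int_\Omega\big(A_{\sigma_j}\nabla Y_j\cdot\nabla\phi+h^{-2}Y_j\phi\big)=-e^{-T/h^2}\int_\Omega y_j(T)\phi\le0,$$

so $\phi=0$. Thus $Y_j\le\max_SY_j$ on $X\setminus R\subset S\cup\Omega'$. Since $U_j=(1+O(h))Y_j$ on $X$, (H3) follows.

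This contradicts Theorem 3. Hence $S=\emptyset$. ∎

## 4. Proof of Theorem 2

We use the standard theory of the Lippmann–Schwinger equation [21, Ch. 8]. By analyticity in $\hat x$ and Rellich's lemma, the total fields $u_j(\cdot,k)$ agree outside a fixed ball for all $k$ in the given interval.

The Lippmann–Schwinger operator is the identity plus a compact operator that is holomorphic in $k\in\mathbb C\setminus(-\infty,0]$. It is injective for $k>0$, by uniqueness for the direct problem. It is also injective for $\operatorname{Im}k>0$. Indeed, an element of its kernel then extends to an $H^1(\mathbb R^d)$ solution, which satisfies $\int|\nabla u|^2=k^2\int n_j|u|^2$ and so vanishes.

The fields are therefore holomorphic in a connected neighborhood of $\{k\ne0:0\le\arg k\le\pi/2\}$. Hence $U_j=u_j(\cdot,i/h)$ satisfy $U_1=U_2$ outside the ball for every $h>0$. These functions are real, and

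$$h^2\Delta U_j=n_jU_j,\qquad U_j-e^{-x\cdot\vartheta/h}\to0\ \text{ as }|x|\to\infty.$$

The maximum principle gives $U_j\ge0$, and Harnack's inequality gives $U_j>0$.

Suppose the essential support $S$ of $n_1-n_2$ is nonempty. Take $X=\mathbb R^d$ and $\sigma_j=1-n_j$, and let $R$ be the unbounded component of $\mathbb R^d\setminus S$. Elliptic unique continuation gives $U_1=U_2$ on $R$. The other components are bounded and have their boundaries in $S$, so $U_j\le\max_SU_j$ on them. Thus (H3) holds.

Divide both solutions by their common value at a fixed point of $R$. Then (H2) follows from (3), whose proof used only the equation and positivity. Condition (H1) holds by definition. This contradicts Theorem 3, Case II. ∎

## 5. Scope of the result

**The connectedness of $H$ cannot be dropped.** Take $\Omega=\{1<|x|<2\}\subset\mathbb R^2$, $f=0$, $K=|x|^{-2}\mathrm{Id}$ and $M=K/2$. Apply a unit flux on the inner circle and measure on the outer circle. For radial $\sigma$, the variable $s=|x|^2/2$ turns (1) into

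$$\partial_tu=\partial_s\big((1-\sigma/2)\,\partial_su\big),\qquad\tfrac12<s<2.$$

The measurement is the time integral of the Neumann heat kernel between the two endpoints. This kernel is symmetric, so an annular lesion and its image under $s\mapsto\frac52-s$ give the same data.

**What is not proved.** The argument gives uniqueness but no stability estimate. It does not cover interfaces with corners, lesions that touch $\partial\Omega$ or overlap the stimulus, or the bidomain model.

## References

1. E. Beretta, C. Cavaterra, L. Ratti, *On the determination of ischemic regions in the monodomain model of cardiac electrophysiology from boundary measurements*, arXiv:1906.06760.
2. A. Aspri, E. Beretta, E. Francini, D. Pierotti, S. Vessella, *On an inverse problem with applications in cardiac electrophysiology*, arXiv:2407.08863.
3. E. Beretta, M. C. Cerutti, D. Pierotti, *On a nonlinear model in domains with cavities arising from cardiac electrophysiology*, arXiv:2106.04213.
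4. E. Beretta, E. Francini, D. Pierotti, E. Sincich, *Recovery of an anisotropic conductivity from the Neumann-to-Dirichlet map in a semilinear elliptic equation*, arXiv:2602.11987.
5. A. Elayyan, V. Isakov, *On uniqueness of recovery of the discontinuous conductivity coefficient of a parabolic equation*, SIAM J. Math. Anal. 28 (1997).
6. M. Ikehata, M. Kawashita, *On reconstruction of inclusions in a heat conductive body from dynamical boundary data over a finite time interval*, arXiv:1003.0947.
7. Y. Kian, Z. Li, Y. Liu, M. Yamamoto, *Unique determination of several coefficients in a fractional diffusion(-wave) equation by a single measurement*, arXiv:1907.02430.
8. G. S. Alberti, S. Sanna, M. Santacesaria, *Inverse problems with a single random experiment*, arXiv:2612.13517.
9. G. Hu, M. Salo, E. V. Vesalainen, *Shape identification in inverse medium scattering problems with a single far-field pattern*, arXiv:1507.07846.
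10. E. Blåsten, H. Liu, *Recovering piecewise constant refractive indices by a single far-field pattern*, arXiv:1705.00815.
11. I. Ben Aïcha, G. Hu, M. Vashisth, J. Zou, *Uniqueness for time-dependent inverse problems with single dynamical data*, arXiv:2004.03510.
12. Rakesh, M. Salo, *The fixed angle scattering problem and wave equation inverse problems with two measurements*, Inverse Problems 36 (2020).
13. G. Hu, H. Liu, *Uniqueness in determining refractive indices by formally-determined far-field data*, arXiv:1308.5955.
14. S. R. S. Varadhan, *On the behavior of the fundamental solution of the heat equation with variable coefficients*, Comm. Pure Appl. Math. 20 (1967).
15. L. C. Evans, H. Ishii, *A PDE approach to some asymptotic problems concerning random differential equations with small noise intensities*, Ann. Inst. H. Poincaré Anal. Non Linéaire 2 (1985).
16. S. Agmon, *Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations*, Princeton University Press, 1982.
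17. H. Kang, J. K. Seo, D. Sheen, *The inverse conductivity problem with one measurement: stability and estimation of size*, SIAM J. Math. Anal. 28 (1997).
18. Y. Y. Li, M. Vogelius, *Gradient estimates for solutions to divergence form elliptic equations with discontinuous coefficients*, Arch. Ration. Mech. Anal. 153 (2000).
19. M. Yamamoto, *Carleman estimates for parabolic equations and applications*, Inverse Problems 25 (2009), 123013.
20. P. Gyrya, L. Saloff-Coste, *Neumann and Dirichlet heat kernels in inner uniform domains*, Astérisque 336 (2011).
21. D. Colton, R. Kress, *Inverse Acoustic and Electromagnetic Scattering Theory*, 3rd ed., Springer, 2013.
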